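\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\dd}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\esslimsup}{ess\,lim\,sup}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}

\title[Weak solutions of the critical focusing wave equation]
{Uniqueness, scattering and blow-up for weak solutions of the energy critical focusing wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $3\le N\le5$, $p=\frac{N+2}{N-2}$, $2^*=p+1$ and $F(u)=|u|^{p-1}u$. We study real valued solutions of
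\begin{equation}\tag{CP}
\begin{cases}
\dd_t^2u-\Delta u=F(u), & (x,t)\in\R^N\times I,\\
\vec u(0)=(u_0,u_1)\in\HH=\dot H^1(\R^N)\times L^2(\R^N),
\end{cases}
\end{equation}
where $\vec u=(u,\dd_tu)$. The energy and the ground state are
\[
E(u_0,u_1)=\int\frac{|\nabla u_0|^2+u_1^2}2-\frac{|u_0|^{2^*}}{2^*},
\qquad W(x)=\Big(1+\frac{|x|^2}{N(N-2)}\Big)^{-\frac{N-2}2}.
\]
The local theory gives a unique maximal \emph{strong solution}. This means that $\vec u$ is continuous in $\HH$ and that $u$ belongs to $L^p_tL^{2p}_x$ on compact time intervals.

Kenig and Merle \cite{KM} proved that if $E(u_0,u_1)<E(W,0)$, the strong solution is global and scatters when $\|\nabla u_0\|_{L^2}<\|\nabla W\|_{L^2}$, and has a bounded interval of existence when $\|\nabla u_0\|_{L^2}>\|\nabla W\|_{L^2}$. Their analysis has been carried to the threshold energy \cite{DM} and slightly above it \cite{KNS}. For large energies, soliton resolution has been obtained for radial solutions (see \cite{DKM13}, \cite{JL}), along a sequence of times for bounded non-radial solutions \cite{DJKM}, and along a subsequence of any sequence of times for bounded global solutions when $N=3$ \cite{CHS}. All these results concern strong solutions.

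The equation makes sense in a much larger class. We call $u$ a \emph{weak solution} on $I$ if it solves the equation in the sense of distributions and each term of its action is finite:
\begin{equation}\label{action}
\int_J\int|\dd_tu|^2+|\nabla u|^2+|u|^{2^*}\,dx\,dt<\infty
\quad\text{for every compact }J\subset I.
\end{equation}
Compactness methods, going back to Segal \cite{Se} in the defocusing case, produce solutions of this kind. Uniqueness is known under further assumptions. Planchon \cite{P} for $N=4,5$, and Bulut, Czubak, Li, Pavlovi\'c and Zhang \cite{BCLPZ} in higher dimensions, proved it when $\vec u\in C(I;\HH)$. They use the endpoint Strichartz estimate, which is false for $N=3$. To our knowledge, uniqueness in $C(I;\HH)$ has remained open in that dimension, for either sign of the non-linearity. In the defocusing case, Struwe \cite{St} proved that smooth solutions are unique among weak solutions with the energy inequality, and Masmoudi and Planchon \cite{MP} proved uniqueness for $N=3$ under local energy inequalities.

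The focusing case has two more difficulties. The energy does not control the norm. Also, uniqueness of weak solutions is false in general: a type II blow-up, run backwards, creates a copy of $W$ from a point.

We show that the dichotomy of \cite{KM} nevertheless holds for every weak solution whose energy stays below that of $W$.

\begin{thm}\label{main}
Let $3\le N\le5$ and let $(u_0,u_1)\in\HH$ satisfy $E(u_0,u_1)<E(W,0)$. Let $u$ be a weak solution of $(CP)$ on an interval $I\ni0$, with
\[
\esssup_{t\in I}E(\vec u(t))<E(W,0).
\]
\begin{enumerate}[i$)$]
\item If $\int|\nabla u_0|^2<\int|\nabla W|^2$, then $u$ is the restriction to $I$ of a strong solution which is defined on $\R$, belongs to $L^{\frac{2(N+1)}{N-2}}(\R^{N+1})$ and scatters. In particular $u$ is determined by its data.
\item If $\int|\nabla u_0|^2>\int|\nabla W|^2$, then $I$ is bounded.
\end{enumerate}
\end{thm}

We do not assume that a Strichartz norm is finite, that $\vec u$ is continuous or even bounded in $\HH$, or that the energy is monotone. Part i) comes from a sharp result for data of any size.

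\begin{thm}\label{ws}
Let $3\le N\le5$.
\begin{enumerate}[i$)$]
\item Let $(u_0,u_1)\in\HH$ be arbitrary, and let $u$ be a weak solution of $(CP)$ on $I\ni0$ with
\begin{equation}\label{hyp}
\esssup_{t\in I}E(\vec u(t))<E(u_0,u_1)+E(W,0).
\end{equation}
Then $u$ equals the strong solution wherever both are defined.
\item For a dense set of $(u_0,u_1)\in\HH$ there is a weak solution of $(CP)$ on an interval $[0,\tau]$, bounded in $\HH$, such that
\[
E(\vec u(t))=E(u_0,u_1)+E(W,0)\quad\text{for }0<t\le\tau.
\]
\end{enumerate}
\end{thm}

So equality cannot be allowed in \eqref{hyp}. By taking small data in ii), we also see that the bound $E(W,0)$ on $E(\vec u(t))$ in Theorem \ref{main} i) cannot be replaced by any larger number. Theorem \ref{ws} i) extends each of the results on strong solutions quoted above to weak solutions with the energy inequality, during the lifespan of the strong solution.

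Section \ref{s:main} contains three further consequences. Solutions in $C(I;\HH)$ are unique, also when $N=3$. For the defocusing equation, all weak solutions that are bounded in $\HH$ are strong. Finally, (CP) has a unique continuation with non-increasing energy through type II singularities, and for the data of Theorem \ref{main} ii) this continuation becomes unbounded in $\HH$ in finite time. The strong solution itself need not do so, since type II blow-up occurs at negative energy (see \cite{KNS}). For radial data and $N=3$, such a continuation was introduced by Krieger and Wong \cite{KW}, who showed that it develops a type I singularity for these data.

Theorem \ref{ws} has a parabolic counterpart in the harmonic map flow from a surface. There Freire \cite{F} proved uniqueness for non-increasing energy, Topping \cite{T} obtained non-uniqueness by reverse bubbling, and Rupflin \cite{R} proved uniqueness when the energy has locally finite variation and its upward jumps are smaller than the energy of a bubble.

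Section \ref{s:lin} states what we use from \cite{KM}. Their scattering theorem for strong solutions is an input, and we do not reprove it. Section \ref{s:var} adapts the potential well estimates of \cite{PS}, \cite{KM} and the Brezis--Lieb lemma \cite{BL} to functions of unbounded size. Sections \ref{s:reg1} and \ref{s:reg2} prove a regularity theorem, Theorem \ref{reg}. In Section \ref{s:reg1} we treat solutions with small oscillation in $\HH$. We estimate the frequencies below $k$ on time intervals of length $L/k$, for all $k$ at once, and argue by induction on $L$. This needs no endpoint estimate. Frequency dependent time intervals are familiar from \cite{BGT} and \cite{KT}, and the telescoping of $F(u)$ is that of Meyer \cite{M}. In Section \ref{s:reg2} we show that $\vec u(t)-\vec u(t_0)$ cannot leave the potential well, by applying the concavity argument of Levine \cite{L} just after a supposed exit time. Inside the well, the oscillation is small at any time where the energy is almost maximal, and regularity spreads from such a time. Section \ref{s:main} completes the proofs.

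We keep to the dimensions of \cite{KM} and do not treat $N\ge6$.

\section{Linear estimates, strong solutions and weak solutions}\label{s:lin}

Intervals have positive length and may contain their endpoints. Neighborhoods are taken relative to the interval under consideration. We write $\|\cdot\|$ for the norm of $\HH$ and $S(t)g$ for the free wave with data $g\in\HH$. We set
\[
X(J)=L^p(J;L^{2p}(\R^N)),\qquad X'(J)=L^{p'}(J;L^{(2p)'}(\R^N)).
\]
Note that $p>2$. Fix a radial $\varphi\in C_0^\infty(\{|\xi|<2\})$ equal to $1$ on $\{|\xi|\le1\}$. For $k\in2^{\mathbb Z}$, let $P_k$ be the Fourier multiplier $\varphi(\xi/k)$. For $t_0\in J$ put
\[
\mathcal Dh(t)=\int_{t_0}^t\frac{\sin((t-s)|\nabla|)}{|\nabla|}h(s)\,ds.
\]

\begin{lem}[Strichartz estimates]\label{str}
With $C$ independent of $J$, $t_0$ and $k$,
\begin{gather*}
\|S(t)g\|_{X(\R)}\le C\|g\|,\qquad
\|\mathcal Dh\|_{X(J)}\le C\|h\|_{L^1(J;L^2)},\\
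\|\mathcal DP_kh\|_{X(J)}\le Ck\|h\|_{X'(J)}.
\end{gather*}
\end{lem}

\begin{proof}
The first two estimates are in \cite{GV}. The first says that $e^{\pm it|\nabla|}|\nabla|^{-1}$ maps $L^2$ to $X$. Composing with the adjoint, we see that
\[
h\mapsto\int e^{\pm i(t-s)|\nabla|}|\nabla|^{-2}h(s)\,ds
\]
maps $X'$ to $X$. Since $p'<p$, the Christ--Kiselev lemma \cite{CK} gives the same bound for the integral from $t_0$ to $t$. We apply it to $|\nabla|P_kh$, whose $X'$ norm is at most $Ck\|h\|_{X'}$.
\end{proof}

\begin{defin}
A \emph{strong solution} on $I$ is a function $u$ with $\vec u\in C(I;\HH)$ and $u\in X(J)$ for compact $J\subset I$, such that $u=S(t-t_0)\vec u(t_0)+\mathcal DF(u)$.
\end{defin}

By the Strichartz estimates and \cite[Remark 2.8]{KM}, this is the class of \cite[Definition 2.13]{KM}. Strong solutions are unique, and the maximal one is defined on an open interval. They conserve the energy, depend continuously on their data and have finite speed of propagation; see \cite[Section 2]{KM}. We need two more results from that paper. Let $q=\frac{2(N+1)}{N-2}$.

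\begin{thm}[{\cite[Theorems 1.1, 2.20, 3.5 and Corollary 7.3]{KM}}]\label{km}
\
\begin{enumerate}[a$)$]
\item Let $\delta>0$, $E(u_0,u_1)\le E(W,0)-\delta$ and $\|\nabla u_0\|_{L^2}<\|\nabla W\|_{L^2}$. Then the strong solution is global and scatters, $\|\nabla u(t)\|_{L^2}<\|\nabla W\|_{L^2}$ for all $t$, and
\[
\sup_t\|\vec u(t)\|+\|u\|_{L^q(\R^{N+1})}\le M(\delta).
\]
\item For each $M$ there is $\eps>0$ with the following property. Let $U$ be a strong solution on $J\ni0$ and let $g\in\HH$. Suppose that
\[
\sup_J\|\vec U(t)\|+\|U\|_{L^q(\R^N\times J)}+\|g\|\le M,\qquad
\|S(t)g\|_{L^q(\R^N\times J)}\le\eps.
\]
Then the strong solution with data $\vec U(0)+g$ exists on $J$.
\end{enumerate}
\end{thm}

\begin{cor}\label{life}
Given $g\in\HH$ and $\delta>0$, there is $\tau>0$ with the following property. If $\zeta=(\zeta_0,\zeta_1)\in\HH$ satisfies $\|\nabla\zeta_0\|_{L^2}<\|\nabla W\|_{L^2}$ and $E(\zeta)\le E(W,0)-\delta$, then the strong solution with data $g+\zeta$ exists on $[-\tau,\tau]$.
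\end{cor}

\begin{proof}
Use a) for the solution $U$ with data $\zeta$, and then b). The norm of $S(t)g$ in $L^q(\R^N\times[-\tau,\tau])$ tends to $0$ with $\tau$.
\end{proof}

\begin{rem}[Values of a weak solution at each time]\label{values}
Let $u$ be a weak solution on $I$. By \eqref{action}, $\vec u(t)\in\HH$ for almost every $t$. Also $F(u)\in L^{(2^*)'}(\R^N\times J)$ for compact $J\subset I$, and $L^{(2^*)'}(\R^N)\subset\dot H^{-1}$. After modifying $\vec u$ on a null set of times, we have for all $s,t\in I$
\begin{align*}
u(t)-u(s)&=\int_s^t\dd_tu &&\text{in }L^2,\\
\dd_tu(t)-\dd_tu(s)&=\int_s^t\big(\Delta u+F(u)\big)&&\text{in }\dot H^{-1}.
\end{align*}
We always use this representative, which gives a meaning to the initial condition. It is continuous with values in tempered distributions. Hence, if $\|\vec u(t)\|\le M$ for almost all $t$ in an interval, the same bound holds for all $t$ in it, and $\vec u$ is weakly continuous in $\HH$ there.

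If $u\in X(J)$, then $F(u)\in L^1(J;L^2)$. By uniqueness for the linear equation, $u$ is then a strong solution on $J$.
\end{rem}

We have no energy identity for weak solutions, but the identity for the $L^2$ norm remains true.

\begin{lem}\label{lev}
Let $u$ be a weak solution on $I$, let $v$ be a free wave with data in $\HH$, and let $z=u-v$. Assume that $z(t_1)\in L^2$ for some $t_1\in I$. Then $y(t)=\int z(t)^2$ belongs to $W^{2,1}(J)$ for compact $J\subset I$, and almost everywhere
\begin{equation}\label{ypp}
y'=2\int z\,\dd_tz,\qquad \frac12y''=\int(\dd_tz)^2-|\nabla z|^2+F(u)z.
\end{equation}
Suppose in addition that, for some $\eta>0$,
\begin{equation}\label{conc}
\frac12y''\ge(2+\eta)\int(\dd_tz)^2+\eta\quad\text{almost everywhere on }I.
\end{equation}
Then $y^{-\eta/2}$ is concave on each interval where $y>0$.
\end{lem}

\begin{proof}
We have $z\in H^1(J;L^2)$ and $\dd_t^2P_kz=\Delta P_kz+P_kF(u)\in L^1(J;L^2)$. Therefore
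\[
\frac12\frac{d^2}{dt^2}\int(P_kz)^2=\int(P_k\dd_tz)^2-|P_k\nabla z|^2+F(u)P_k^2z.
\]
Since $z$ satisfies \eqref{action}, the right side converges in $L^1(J)$ as $k\to\infty$. This gives \eqref{ypp}. From \eqref{conc} and the Cauchy--Schwarz inequality we get $yy''\ge(1+\frac\eta2)(y')^2$, that is, $(y^{-\eta/2})''\le0$.
\end{proof}

\section{Variational estimates}\label{s:var}

For $g=(g_0,g_1)\in\HH$ let
\[
D(g)=\int|\nabla g_0|^2,\qquad K(g)=\int g_1^2,\qquad V(g)=\int|g_0|^{2^*},
\]
and $m=1+D+K+V$. We also write $D(g_0)$ and $V(g_0)$. Thus $E=\frac12(D+K)-\frac1{2^*}V$. Put $D_W=D(W)$ and $E_W=E(W,0)=D_W/N$. The sharp Sobolev inequality (\cite{A}, \cite{Ta}) reads $V\le D\,(D/D_W)^{\frac2{N-2}}$. Consequently,
\begin{equation}\label{well}
D(g)\le D_W\quad\Longrightarrow\quad V(g)\le D(g)\ \text{ and }\ \|g\|^2\le NE(g).
\end{equation}

The next lemma allows an error in the energy which is proportional to the size of $g$.

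\begin{lem}\label{var}
For every $\delta>0$ there is $\eta>0$ such that each $g\in\HH$ with
\[
E(g)\le E_W-\delta+\eta\,m(g)
\]
satisfies one of the following:
\begin{enumerate}[a$)$]
\item $D(g)\le D_W-\eta$ and $m(g)\le C_N$;
\item $D(g)>D_W$ and $V(g)-D(g)-K(g)\ge2\eta\,m(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\delta<E_W$. Suppose first that $D\le D_W$. By \eqref{well}, $m\le1+2(D+K)$ and $D+K\le D_W-N\delta+N\eta m$. If $\eta\le\frac1{4N}$, this gives $m\le C_N$. Then a) holds for $\eta$ small.

Suppose now that $D>D_W$. Then $E_W-\delta\le(\frac1N-\frac\delta{D_W})D$. Since $\frac12-\frac1N=\frac1{2^*}$, the hypothesis gives
\[
V\ge\Big(1+\frac{2^*\delta}{D_W}\Big)D+\frac N{N-2}K-2^*\eta m.
\]
So $Y=V-D-K$ satisfies $c(D+K)\le Y+2^*\eta m$, where $c=c(\delta)>0$. As $D>D_W$,
\[
m=1+Y+2(D+K)\le Y+C(D+K)\le Y+\frac Cc\,(Y+2^*\eta m).
\]
For $\eta$ small we deduce $m\le2(1+C/c)Y$. After decreasing $\eta$ again, this gives b).
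\end{proof}

The following version of the Brezis--Lieb lemma does not require $z_n$ to be bounded.

\begin{lem}\label{bl}
Let $f_n\to f$ in $\dot H^1$, and let $z_n\in\dot H^1$ tend to $0$ in $L^2_{\rm loc}$. With $\mu_n=1+D(z_n)+V(z_n)$,
\begin{align*}
D(f_n+z_n)&=D(f)+D(z_n)+o(\mu_n),\\
V(f_n+z_n)&=V(f)+V(z_n)+o(\mu_n),\\
\int F(f_n+z_n)z_n&=V(z_n)+o(\mu_n).
\end{align*}
If $g,\zeta_n\in\HH$, the first component of $\zeta_n$ tends to $0$ in $L^2_{\rm loc}$, and the second tends to $0$ in distributions, then
\begin{equation}\label{Edec}
E(g+\zeta_n)=E(g)+E(\zeta_n)+o(m(\zeta_n)).
\end{equation}
\end{lem}

\begin{proof}
By H\"older's inequality, replacing $f_n$ by $f$ changes each left side by $o(\mu_n)$. Approximating $f$ by test functions, we get $|\int\nabla f\cdot\nabla z_n|\le\eps\|\nabla z_n\|_{L^2}+o(1)$ for each $\eps>0$. This proves the first formula. The same argument applies to $K$.

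Let $\Phi(a,b)$ be either $|a+b|^{2^*}-|a|^{2^*}-|b|^{2^*}$ or $F(a+b)b-|b|^{2^*}$. Then $\Phi$ is continuous, $\Phi(a,0)=0$, and $|\Phi(a,b)|\le\eps|b|^{2^*}+C_\eps|a|^{2^*}$. By dominated convergence along almost everywhere convergent subsequences,
\[
\int\big(|\Phi(f,z_n)|-\eps|z_n|^{2^*}\big)_+\longrightarrow0.
\]
Hence $\int|\Phi(f,z_n)|\le\eps\mu_n+o(1)$. This proves the other two formulas, and \eqref{Edec} follows.
\end{proof}

\section{Regularity Theorem. Part 1: Solutions with small oscillation}\label{s:reg1}

Both theorems of the introduction rest on the next result. Its proof ends in Section \ref{s:reg2}.

\begin{thm}\label{reg}
Let $u$ be a weak solution on $I$. Let $t_0\in I$ be such that $\vec u(t_0)\in\HH$ and
\begin{equation}\label{loc}
\esslimsup_{t\to t_0,\ t\in I}E(\vec u(t))<E(\vec u(t_0))+E_W.
\end{equation}
Then $u$ is a strong solution on a neighborhood of $t_0$ in $I$.
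\end{thm}

We begin with a perturbative statement. The sign of $F$ plays no role in the rest of this section.

\begin{prop}\label{epsreg}
For every $M>0$ there is $\eps_0>0$ with the following property. Let $u$ be a weak solution on a compact interval $I$, and assume that for all $s\in I$
\[
\|\vec u(s)\|\le M,\qquad \|S(t-s)\vec u(s)\|_{X(I)}\le\eps_0.
\]
Then $u$ is a strong solution on $I$.
\end{prop}

\begin{proof}
For $L>0$ define
\[
\Lambda(L)=\sup\big\{\|P_ku\|_{X(J)}:\ k\in2^{\mathbb Z},\ J\subset I\text{ an interval},\ k|J|\le L\big\}.
\]
Since $\frac N{2^*}-\frac N{2p}=\frac1p$, the Bernstein and Sobolev inequalities give $\|P_ku(t)\|_{L^{2p}}\le CMk^{1/p}$. This proves the first of the two bounds
\begin{equation}\label{triv}
\Lambda(L)\le CML^{1/p},\qquad \Lambda(2L)\le2^{1/p}\Lambda(L).
\end{equation}
The second follows by cutting $J$ in half. We claim that
\begin{equation}\label{boot}
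\Lambda(L)\le C_0\big(\eps_0+\Lambda(L)^p+M\Lambda(L)^{p-1}\big),
\end{equation}
where $C_0$ depends only on $N$, and in particular not on $L$.

Fix $k$ and $J$ with $k|J|\le L$. For $n\ge0$ let $u^{(n)}=P_{2^nk}u$. By \eqref{triv},
\begin{equation}\label{high}
\|u^{(n)}\|_{X(J)}\le\Lambda(2^nL)\le2^{n/p}\Lambda(L).
\end{equation}
The Fourier transform of $u^{(n+1)}-u^{(n)}$ vanishes for $|\xi|\le2^nk$, so
\begin{equation}\label{l2}
\|u^{(n+1)}-u^{(n)}\|_{L^\infty(J;L^2)}\le\frac{CM}{2^nk}.
\end{equation}
For each $t$ we have $u^{(n)}(t)\to u(t)$ in $L^{2^*}$, with norms bounded by $CM$. Therefore
\[
F(u)=F(u^{(0)})+\sum_{n\ge0}h_n,\qquad h_n=F(u^{(n+1)})-F(u^{(n)}),
\]
with convergence in $L^1(J;L^{(2^*)'})$. After applying $P_k$, the series converges in $L^1(J;L^2)$. Pointwise,
\[
|h_n|\le C|u^{(n+1)}-u^{(n)}|\,\big(|u^{(n+1)}|+|u^{(n)}|\big)^{p-1}.
\]
Now $\frac1{p'}=\frac{p-1}p$ and $\frac1{(2p)'}=\frac12+\frac{p-1}{2p}$. H\"older's inequality, \eqref{high} and \eqref{l2} give
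\begin{equation}\label{gain}
k\|h_n\|_{X'(J)}\le CM2^{-n}\big(2^{n/p}\Lambda(L)\big)^{p-1}=CM2^{-n/p}\Lambda(L)^{p-1}.
\end{equation}
Take $s\in J$. The function $P_ku$ solves the linear equation with source $P_kF(u)$, so
\[
P_ku=P_kS(t-s)\vec u(s)+\mathcal DP_kF(u^{(0)})+\sum_{n\ge0}\mathcal DP_kh_n,
\]
where the integral in $\mathcal D$ starts at $s$. We estimate the three terms in $X(J)$ by Lemma \ref{str}. The first is at most $C\eps_0$. The second is at most $C\|F(u^{(0)})\|_{L^1(J;L^2)}\le C\Lambda(L)^p$. By \eqref{gain}, the series is at most $CM\Lambda(L)^{p-1}$. Taking the supremum over $k$ and $J$ proves \eqref{boot}.

Since $p>2$, we can choose $\eps_0$ so that
\[
(4C_0\eps_0)^p+M(4C_0\eps_0)^{p-1}\le\eps_0.
\]
By \eqref{triv}, $\Lambda(L)\le2C_0\eps_0$ for small $L$. If this bound holds for some $L$, then $\Lambda(2L)\le4C_0\eps_0$ by \eqref{triv}, and \eqref{boot} improves this to $\Lambda(2L)\le2C_0\eps_0$. So the bound holds for all $L$. Thus $\|P_ku\|_{X(I)}\le2C_0\eps_0$ for every $k$. Letting $k\to\infty$ we get $u\in X(I)$, and Remark \ref{values} applies.
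\end{proof}

\begin{cor}\label{osc}
For every $M>0$ there is $\eps_1(M)>0$ with the following property. Let $u$ be a weak solution on $I$ with $\sup_I\|\vec u(t)\|\le M$. If $s\in I$ and
\[
\limsup_{t\to s,\ t\in I}\|\vec u(t)-\vec u(s)\|\le\eps_1(M),
\]
then $u$ is a strong solution on a neighborhood of $s$ in $I$.
\end{cor}

\begin{proof}
Let $J$ be a short compact interval which is a neighborhood of $s$ in $I$. For $s'\in J$, Lemma \ref{str} gives
\[
\|S(t-s')\vec u(s')\|_{X(J)}\le\|S(t)\vec u(s)\|_{X([-|J|,|J|])}+2C\eps_1.
\]
This is at most $\eps_0$ if $\eps_1=\eps_0/(4C)$ and $J$ is short enough.
\end{proof}

\section{Regularity Theorem. Part 2: Energy trapping and end of the proof}\label{s:reg2}

For strong solutions, trapping in the potential well follows from the continuity of $D$. A weak solution could jump out of the well. We exclude this by using the equation.

\begin{prop}[Energy trapping]\label{trap}
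Under the hypotheses of Theorem \ref{reg}, there are $\delta>0$ and a compact interval $J$, which is a neighborhood of $t_0$ in $I$, such that $w(t)=\vec u(t)-\vec u(t_0)$ satisfies
\[
w(t)\in\HH,\qquad D(w(t))\le D_W,\qquad E(w(t))\le E_W-\delta
\]
for every $t\in J$.
\end{prop}

\begin{proof}
Write $\vec u(t_0)=f=(f_0,f_1)$. By \eqref{loc} we can choose $\delta$, $J$ and a set $J^*$ of full measure in $J$ on which $\vec u(t)\in\HH$ and $E(\vec u(t))\le E(f)+E_W-2\delta$. By Remark \ref{values} and \eqref{Edec},
\begin{equation}\label{Ew}
E(w(t))\le E_W-2\delta+o\big(m(w(t))\big)\quad\text{as }t\to t_0,\ t\in J^*.
\end{equation}
Let $\eta$ be given by Lemma \ref{var} for $2\delta$. After shrinking $J$, one of the two alternatives of that lemma holds for $w(t)$ at each $t\in J^*$.

The map $t\mapsto u(t)-f_0$ is continuous in $L^2$. So its Dirichlet integral, with values in $[0,\infty]$, is lower semicontinuous. The set
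\[
O=\Big\{t\in J:\ \int|\nabla(u(t)-f_0)|^2>D_W\Big\}
\]
is therefore open in $J$, and $t_0\notin O$. We claim that $O$ is empty.

Suppose that $t_2\in O$. Reversing time if necessary, assume $t_2>t_0$. Let $t_1$ be the largest point of $[t_0,t_2]\setminus O$. Then $(t_1,t_2]\subset O$, and $a=u(t_1)-f_0$ belongs to $H^1$ with $D(a)\le D_W$. By \eqref{well},
\begin{equation}\label{apos}
D(a)-V(a)\ge0.
\end{equation}
We do not know that $\dd_tu(t_1)\in L^2$. So we let $v$ be the free wave with
\[
\vec v(t_1)=(u(t_1),f_1)\in\HH,
\]
and we set $z=u-v$ and $y=\int z^2$. Then $y(t_1)=0$. As $t\downarrow t_1$ we have $z(t)\to0$ in $L^2$, and
\[
w(t)=\vec z(t)+(\vec v(t)-f),\qquad \vec v(t)-f\to(a,0)\ \text{ in }\HH.
\]
In particular $m(\vec z(t))$ is comparable to $m=m(w(t))$. As $t\downarrow t_1$ in $J^*$, Lemma \ref{bl} and the convergence $\dd_tv(t)\to f_1$ in $L^2$ give
\begin{align*}
D(w)&=D(a)+D(z)+o(m),& K(w)&=K(\vec z)+o(m),\\
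V(w)&=V(a)+V(z)+o(m),& \int F(u)z&=V(z)+o(m).
\end{align*}
At these times alternative b) of Lemma \ref{var} holds for $w$. Hence \eqref{ypp} and \eqref{apos} yield
\begin{align*}
\frac12y''&=2K(\vec z)+\big[V(w)-D(w)-K(w)\big]+\big[D(a)-V(a)\big]+o(m)\\
&\ge2K(\vec z)+2\eta m-o(m).
\end{align*}
Since $m\ge1+K(\vec z)-o(m)$, inequality \eqref{conc} holds on some interval $(t_1,t_1+\tau)$. There $y$ is non-negative and strictly convex, with $y(t_1)=0$, so $y>0$. By Lemma \ref{lev}, $y^{-\eta/2}$ is concave on $(t_1,t_1+\tau)$. But it tends to $+\infty$ at $t_1$, whereas a concave function on a bounded interval is bounded above. This contradiction proves that $O$ is empty.

Thus alternative a) holds on $J^*$. In particular $m(w(t))\le C_N$ there. By \eqref{Ew}, we can shrink $J$ so that $E(w(t))\le E_W-\delta$ on $J^*$. By Remark \ref{values}, $w(t)$ belongs to $\HH$ and is bounded for all $t\in J$.

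It remains to prove the energy bound at an arbitrary $t\in J$. Take $t_n\in J^*$ tending to $t$, and let $\zeta_n=w(t_n)-w(t)$. By Lemma \ref{bl},
\[
D(\zeta_n)\le D(w(t_n))+o(1)\le D_W-\eta+o(1).
\]
So $E(\zeta_n)\ge0$ for large $n$, by \eqref{well}. Then \eqref{Edec} gives $E(w(t))\le\liminf E(w(t_n))\le E_W-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reg}]
Let $J$, $\delta$ and $w$ be as in Proposition \ref{trap}. By \eqref{well}, $E(w(t))\ge0$ and $\|w(t)\|^2\le D_W-N\delta$ on $J$. So
\[
M=\sup_J\|\vec u(t)\|\qquad\text{and}\qquad e^*=\sup_JE(\vec u(t))
\]
are finite.

Fix $s\in J$ and let $\zeta(t)=\vec u(t)-\vec u(s)=w(t)-w(s)$. We apply Lemma \ref{bl} to both of these decompositions. As $t\to s$ in $J$,
\begin{align}
D(\zeta(t))&\le D(w(t))+o(1)\le D_W-N\delta+o(1),\label{z1}\\
E(\zeta(t))&=E(w(t))-E(w(s))+o(1)\le E_W-\delta+o(1),\label{z2}\\
E(\zeta(t))&=E(\vec u(t))-E(\vec u(s))+o(1).\label{z3}
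\end{align}
From \eqref{well}, \eqref{z1} and \eqref{z3} we obtain
\begin{equation}\label{z4}
\limsup_{t\to s,\ t\in J}\|\vec u(t)-\vec u(s)\|^2\le N\big(e^*-E(\vec u(s))\big).
\end{equation}

Choose $s_0\in J$ with $N(e^*-E(\vec u(s_0)))\le\eps_1(M)^2$. Let $U$ be the maximal strong solution with $\vec U(s_0)=\vec u(s_0)$, and let $I_U$ be its interval of existence. Consider the non-empty set
\[
Z=\{t\in J\cap I_U:\ \vec u(t)=\vec U(t)\}.
\]

If $s\in Z$, then $E(\vec u(s))=E(\vec u(s_0))$, because $U$ conserves the energy. By \eqref{z4} and Corollary \ref{osc}, $u$ is a strong solution near $s$ in $J$, and so it equals $U$ there. Thus $Z$ is open in $J$.

Now let $t_n\in Z$ tend to $s\in J$. Then $\vec U(t_n)=\vec u(s)+\zeta(t_n)$. By \eqref{z1}, \eqref{z2} and Corollary \ref{life}, there is $\tau>0$ such that $[t_n-\tau,t_n+\tau]\subset I_U$ for all large $n$. Hence $s\in I_U$. By continuity in distributions, $\vec u(s)=\vec U(s)$. Thus $Z$ is closed in $J$.

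It follows that $Z=J$, which proves the theorem.
\end{proof}

\section{Main Theorems}\label{s:main}

\begin{proof}[Proof of Theorem \ref{ws}]
i) Let $v$ be the maximal strong solution with data $(u_0,u_1)$, defined on $I_v$. The set of $t\in I\cap I_v$ with $\vec u(t)=\vec v(t)$ contains $0$, and it is closed in $I\cap I_v$ by Remark \ref{values}. At a point $t_0$ of this set we have $E(\vec u(t_0))=E(u_0,u_1)$, so \eqref{hyp} implies \eqref{loc}. By Theorem \ref{reg} and the uniqueness of strong solutions, the set is also open. So it is all of $I\cap I_v$.

ii) Let $W_\lambda=\lambda^{-\frac{N-2}2}W(\cdot/\lambda)$. We use the existence of type II blow-up with one bubble, with time reversed. There are a strong solution $U$ on an interval $(0,t_*]$, a function $\lambda(t)\to0$ and $g\in\HH$ such that
\begin{equation}\label{bubble}
\vec U(t)-(W_{\lambda(t)},0)\longrightarrow g\quad\text{in }\HH\text{ as }t\downarrow0.
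\end{equation}
This is proved in \cite{KST} (together with \cite{DKM11}) for $N=3$, in \cite{HR} for $N=4$, and in \cite{J} for $N=5$.

Let $\chi\in C_0^\infty(\{|x|<2\})$ equal $1$ on $\{|x|\le1\}$, and put $\chi_\rho=\chi(\cdot/\rho)$. Let $U^0$ be the strong solution with data $g$ at time $0$. For fixed $\rho$, the data $(1-\chi_\rho)\vec U(s)+\chi_\rho g$ agree with $\vec U(s)$ on $\{|x|>2\rho\}$, and they converge to $g$ in $\HH$ as $s\downarrow0$. We use finite speed of propagation and continuous dependence, and then let $\rho\to0$. This shows that $U=U^0$ on $\{|x|>t\}$ for small $t>0$.

Given $h\in\HH$, let $f=h+\chi_\rho(g-h)$. By Hardy's inequality, $f\to h$ in $\HH$ as $\rho\to0$, so the data $f$ of this form are dense. Let $v$ be the strong solution with data $f$. For small $t$ we have $v=U^0$ on $\{|x|<\rho-t\}$. For small $\tau<\rho/2$ define
\[
u=v+U-U^0,\qquad 0<t\le\tau.
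\]
Then $u=U$ on $\{|x|<\rho-t\}$ and $u=v$ on $\{|x|>t\}$. These two open sets cover the slab, so $u$ solves the equation. It is a strong solution on $(0,\tau]$. By \eqref{bubble}, $\vec u(t)-(W_{\lambda(t)},0)\to f$ in $\HH$. Hence $u$ is a weak solution on $[0,\tau]$, bounded in $\HH$, with $\vec u(0)=f$. By conservation of energy on $(0,\tau]$ and \eqref{Edec}, $E(\vec u(t))=E(f)+E_W$ for $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
i) By \eqref{well} we have $E(u_0,u_1)\ge0$, so \eqref{hyp} holds. The claim follows from Theorem \ref{ws} i) and Theorem \ref{km} a).

ii) Choose $\delta>0$ such that $\vec u(t)\in\HH$ and $E(\vec u(t))\le E_W-\delta$ for almost every $t\in I$. Let $\eta$ be given by Lemma \ref{var}. Suppose that alternative a) holds for $\vec u(t)$ at one of these times. Part i), with this $t$ as initial time, shows that $u$ is a strong solution on $I$. Theorem \ref{km} a) then gives $D(u_0)<D_W$, contrary to our assumption. Therefore, for almost every $t\in I$,
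\begin{equation}\label{out}
V(\vec u(t))-D(\vec u(t))-K(\vec u(t))\ge2\eta\,m(\vec u(t)).
\end{equation}

Finite speed of propagation is not available for $u$, so we cannot handle $u_0\notin L^2$ by a spatial cut-off as in \cite{KM}. We subtract a small free wave instead. Given $\eps\in(0,1)$, choose $b\in\dot H^1$ with $u_0-b\in C_0^\infty$ and $\|\nabla b\|_{L^2}\le\eps$. Let $v=S(t)(b,0)$, $z=u-v$ and $y=\int z^2$. We have $\|\vec v(t)\|\le\eps$ for all $t$. So, by the H\"older and Sobolev inequalities,
\[
|D(z)-D(u)|+|K(\vec z)-K(\vec u)|+\Big|\int F(u)z-V(u)\Big|\le C\eps\,m(\vec u).
\]
If $\eps$ is small, \eqref{ypp} and \eqref{out} show that \eqref{conc} holds on all of $I$.

Suppose that $\sup I=+\infty$. Since $y''\ge2\eta$, both $y$ and $y'$ are positive for large $t$. By Lemma \ref{lev}, $y^{-\eta/2}$ is then positive, concave and strictly decreasing on a half-line, which is impossible. The same argument applies to negative times.
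\end{proof}

We finish with the consequences announced in the introduction. The first needs no assumption on the energy.

\begin{cor}
Let $3\le N\le5$, and let $u$ be a weak solution on $I$ with $\vec u\in L^\infty_{\rm loc}(I;\HH)$. Let $\Sigma$ be the set of times near which $u$ is not a strong solution. Then $\Sigma$ is closed and nowhere dense in $I$, and
\[
\esslimsup_{t\to s}E(\vec u(t))\ge E(\vec u(s))+E(W,0)\quad\text{for every }s\in\Sigma.
\]
If $\vec u\in C(I;\HH)$, or just if $t\mapsto E(\vec u(t))$ is continuous, then $u$ is a strong solution on $I$.
\end{cor}

\begin{proof}
The inequality is Theorem \ref{reg}, and the last sentence follows from it. The set $\Sigma$ is closed by definition. The function $\|\vec u(t)\|$ is lower semicontinuous, so it is continuous on a dense set by Baire's theorem. At such points $\vec u$ is strongly continuous, and Corollary \ref{osc} applies.
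\end{proof}

We say that a weak solution on $[0,T)$ is \emph{dissipative} if $\vec u\in L^\infty_{\rm loc}([0,T);\HH)$ and $t\mapsto E(\vec u(t))$ is non-increasing.

\begin{cor}
Let $3\le N\le5$ and $(u_0,u_1)\in\HH$. There is a dissipative solution $u$ of $(CP)$ on an interval $[0,T^*)$ such that every dissipative solution of $(CP)$ is a restriction of $u$. It has the following properties.
\begin{enumerate}[i$)$]
\item It is a strong solution away from a set of times with no accumulation point in $[0,T^*)$. At each of these times the energy drops by at least $E(W,0)$.
\item If $T^*<\infty$, then $\limsup_{t\uparrow T^*}\|\vec u(t)\|=\infty$. If $T^*=\infty$, there are at most $E(u_0,u_1)/E(W,0)$ singular times.
\item If $E(u_0,u_1)<E(W,0)$ and $\int|\nabla u_0|^2>\int|\nabla W|^2$, then $T^*<\infty$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $T_0=0$. Given $\vec u(T_j)\in\HH$, let $u$ be the maximal strong solution with these data on $[T_j,T_{j+1})$. If $T_{j+1}=\infty$, or if $\vec u$ is unbounded on this interval, we stop and set $T^*=T_{j+1}$. Otherwise $u$ is a weak solution on $[T_j,T_{j+1}]$, and Remark \ref{values} defines $\vec u(T_{j+1})\in\HH$. By maximality, $u$ is not a strong solution up to $T_{j+1}$. So Theorem \ref{reg}, applied at $T_{j+1}$, gives
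\[
E(\vec u(T_{j+1}))\le E(\vec u(T_j))-E_W,
\]
and we continue. If the construction never stops, we set $T^*=\lim T_j$. In that case $E(\vec u(T_j))\to-\infty$, so $\|\vec u(T_j)\|\to\infty$.

Since $\vec u$ is continuous in distributions at each $T_j$, the function $u$ is a dissipative solution on $[0,T^*)$. It satisfies i) and the first part of ii). By Theorem \ref{ws} i), weak continuity and induction on $j$, any other dissipative solution agrees with $u$ where both are defined. It cannot extend past $T^*$, because $\vec u$ is unbounded there.

Part iii) follows from Theorem \ref{main} ii). The same theorem and \eqref{well} show that $T^*<\infty$ as soon as some $E(\vec u(T_j))$ is negative. This gives the bound on the number of singular times.
\end{proof}

\begin{cor}
Let $3\le N\le5$. Every weak solution of the defocusing equation $\dd_t^2u-\Delta u=-F(u)$ with $\vec u\in L^\infty_{\rm loc}(I;\HH)$ is the restriction of a global strong solution. In particular, such solutions are determined by their data and conserve the energy.
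\end{cor}

\begin{proof}
We may assume that $I$ is compact. Let $M=\sup_I\|\vec u(t)\|$. The energy is now $E_+=\frac12(D+K)+\frac1{2^*}V$, and $\|g\|^2\le2E_+(g)$ for all $g\in\HH$. Let $e^*=\sup_IE_+(\vec u(t))$. As in \eqref{z4}, Lemma \ref{bl} gives
\[
\limsup_{t\to s}\|\vec u(t)-\vec u(s)\|^2\le2\big(e^*-E_+(\vec u(s))\big)\quad\text{for all }s\in I.
\]
Choose $s_0$ for which the right side is at most $\eps_1(M)^2$. The strong solution $U$ with $\vec U(s_0)=\vec u(s_0)$ is global by \cite{SS}, and it conserves $E_+$. The set where $\vec u=\vec U$ is closed in $I$. It is open by Corollary \ref{osc}, which holds for both signs. So it is all of $I$.
\end{proof}

\end{document}
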